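\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\mD}{\mathcal D}
\newcommand{\mG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title[Ground states of the disordered Heisenberg ferromagnet]{Harmonic maps and ground states of the disordered Heisenberg ferromagnet in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
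We prove that the classical Heisenberg ferromagnet on $\Z^3$ with independent, identically distributed couplings almost surely has no nonconstant ground states. The law of the couplings can be any compactly supported measure on $(0,\infty)$ other than a point mass. Since the model with constant couplings has ground states carrying a point defect, the set of ground states changes under arbitrarily weak disorder. The proof identifies the large-scale limit of a nonconstant ground state with the harmonic map $x/|x|$, and shows that any two such states agree at infinity so closely that their cores can be exchanged at no cost in energy.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Ground states of disordered ferromagnets}
Let $J=(J_b)$ be a family of positive couplings on the nearest-neighbor bonds of $\Z^d$. A configuration $\sigma\colon\Z^d\to\Sp^{N-1}$ is called a \emph{ground state} if the formal energy
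$$
H_J(\sigma)=\sum_b J_b|\nabla_b\sigma|^2,\qquad |\nabla_{\{x,x'\}}\sigma|:=|\sigma(x)-\sigma(x')|,
$$
cannot be lowered by changing finitely many spins. Constant configurations are ground states. When the $J_b$ are independent with a common law $\nu$, the existence of any others is an event of probability zero or one, and deciding which is a long-standing problem in the theory of disordered systems (see \cite{New} and \cite[Question 1.1]{BGP}).

The problem has been posed and studied mainly for Ising spins, $N=1$. For $d=2$ it is equivalent to the bigeodesics problem of first-passage percolation \cite{New}, to which a negative answer is given in the recent preprint \cite{OAI}. For $d\geq4$, Bassan, Gilboa and Peled \cite{BGP} constructed nonconstant ground states when $\nu$ is sufficiently concentrated. In all dimensions, Wehr and Wasielak \cite{WW} excluded nonconstant ground states that depend on $J$ in a translation-covariant way.

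For vector spins, domain walls are replaced by defects of higher codimension. In the Heisenberg model $N=3$ on $\Z^3$ these are points, called \emph{hedgehogs}, and they do occur in ground states when the couplings are constant (an elementary argument is recorded in the appendix). The energy of a hedgehog in a ball grows linearly with the radius, so a finite modification of the couplings affects only a vanishing fraction of it. We know of no earlier result deciding whether such ground states survive in the presence of disorder. Our main theorem shows that they do not.

\begin{theorem}\label{main.thm}
Let $N\geq 3$, and let the couplings $J_b$ on $\Z^3$ be independent with law $\nu$, where $\nu$ is compactly supported in $(0,\infty)$ and is not a point mass. Then almost surely every ground state $\sigma\colon\Z^3\to\Sp^{N-1}$ is constant.
\end{theorem}

No covariance or growth condition is imposed on $\sigma$, and $\nu$ may have atoms. The essential case is $N=3$. For $N\geq4$ there are no point defects even in the continuum \cite{SU84}, and the conclusion is reached early in the proof. By compactness, Theorem \ref{main.thm} has the following consequences in finite volume and at low temperature.

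\begin{corollary}\label{main.cor}
In the setting of Theorem \ref{main.thm}, almost surely the following hold for every bond $b$.
\begin{itemize}
\item[(i)] The supremum of $|\nabla_b\sigma|$ over all minimizers in $[-L,L]^3$, with arbitrary boundary conditions, tends to $0$ as $L\to\infty$.
\item[(ii)] The supremum of the mean of $|\nabla_b\sigma|^2$ over all Gibbs measures at temperature $T$ tends to $0$ as $T\to0$.
\end{itemize}
\end{corollary}

\subsection{A comparison theorem for hedgehogs}
The analytic part of the argument is deterministic. It applies to \emph{regular} environments $J$, meaning those whose correctors in the sense of homogenization grow slowly (Definition \ref{reg.def}). Independent couplings are almost surely regular, and so are constant ones.

\begin{theorem}\label{comp.thm}
Let $J,J'$ be regular environments with the same homogenized constant, differing on finitely many bonds. If $\sigma,\sigma'\colon\Z^3\to\Sp^2$ are nonconstant ground states for $J$ and $J'$ respectively, then
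$$
\sum_b (J_b-J_b')\left(|\nabla_b\sigma|^2-|\nabla_b\sigma'|^2\right)\leq0 .
$$
\end{theorem}

For two minimizers in a finite box with the same boundary values, this inequality is immediate. The content of the theorem is that all nonconstant ground states behave as though they shared one boundary condition at infinity.

\subsection{Ideas of the proofs}
We first show that a ground state converges on large scales to an energy-minimizing harmonic map. This step combines familiar tools: the projection method of Hardt, Kinderlehrer and Lin \cite{HKL}, the compactness method of Avellaneda and Lin \cite{AvL}, and the corrector bounds of \cite{GO,GNO,BMN}. Related results include the qualitative stochastic homogenization of harmonic maps in \cite{ABMN} and the regularity theory for lattice harmonic maps of Garban and de Montgolfier \cite{GM}. By the classification of Brezis, Coron and Lieb \cite{BCL}, the limit of a nonconstant ground state is $x/|x|$ up to an orthogonal map.

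This is far from sufficient for Theorem \ref{comp.thm}. Exchanging two ground states inside $B_R$ costs about $R$ times the square of their distance near $\partial B_R$, so that distance has to be $o(R^{-1/2})$. We therefore compare the two states with each other rather than with $x/|x|$. Their normalized difference converges to a Jacobi field along $x/|x|$, which can be analyzed by its growth modes in the manner of Simon \cite{Sim85}; compare \cite{AFK} for differences of solutions in convex problems. Apart from rotations, the only modes that neither grow nor decay at least like $R^{-1}$ are the conformal gradient fields of $\Sp^2$. In the continuum, these are detected by moving the singular point \cite{BCL}. That variation is not available in a fixed environment, but we show that the resulting balancing condition holds up to an error $R^{-1/80}$. Any power suffices, because a neutral mode can only decay more slowly than every power.

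Theorem \ref{main.thm} then follows by resampling one coupling. If hedgehogs exist, stationarity provides some with arbitrarily small gradient on a given bond, and Theorem \ref{comp.thm} forces every hedgehog to have zero gradient on all but the weakest bonds. This is incompatible with the value of the homogenized constant.

\subsection{Discussion}
The proof does not cover $N=2$, where the defects in $\Z^3$ are lines, or laws $\nu$ whose support reaches $0$ or $\infty$. It also gives no rate in Corollary \ref{main.cor}. For point defects in higher dimensions, $d=N$, a bounded displacement of the core can be undone at scale $R$ at a cost of order $R^{d-4}$. This suggests that $d=4$ is borderline and that hedgehogs may survive the disorder for $d\geq5$, but we prove nothing in that direction.

\section{Compactness and partial regularity for ground states}

We normalize the couplings so that $1\leq J_b\leq\Lambda$, and write $J_i(x)$ for the coupling of the bond $\{x,x+e_i\}$. Throughout, $N\geq3$. In this section, constants depend only on $N$ and $\Lambda$ unless stated otherwise.

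It is convenient to work on $\R^3$. Given a center $x_0\in\R^3$ and a scale $R\geq1$, we set $h=1/R$ and identify $\sigma$ and $J_i$ with the piecewise constant functions $\sigma(\lfloor x_0+Ry\rfloor)$ and $J_i(\lfloor x_0+Ry\rfloor)$ of $y\in\R^3$. We then speak of a ground state \emph{at mesh $h$}. For any function $w$ on $\R^3$, put
$$
D_iw=\frac{w(\cdot+he_i)-w}{h},\qquad D_i^-w=\frac{w-w(\cdot-he_i)}{h},
$$
$$
e(w)=\sum_iJ_i|D_iw|^2,\qquad Lw=\sum_iD_i^-(J_iD_iw).
$$
Arguing on each coset of $h\Z^3$, we see that a ground state minimizes $\int e(\cdot)$ among all measurable sphere-valued maps agreeing with it outside a bounded set. Varying a single spin gives
\begin{equation}\label{el}
-L\sigma=V\sigma,\qquad V:=\frac12\sum_i\left(J_i|D_i\sigma|^2+(J_i|D_i\sigma|^2)(\cdot-he_i)\right).
\end{equation}

Two standard facts about piecewise constant functions will be used freely; both follow by multilinear interpolation. If $r\geq h$ and $c$ is the mean of $w$ on $B_r$, then $\int_{B_r}|w-c|^2\leq Cr^2\int_{B_{4r}}|Dw|^2$. If $h_n\to0$ and $w_n$, $Dw_n$ are bounded in $L^2_\loc$, then along a subsequence $w_n\to w$ and $Dw_n\rightharpoonup\nabla w$ in $L^2_\loc$.

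\subsection{Energy bounds}
The following lattice version of the projection lemma of \cite{HKL} allows competitors that leave the sphere. Write $\mu(p)=|1-|p|^2|$.

\begin{lemma}\label{proj.lem}
Let $\sigma$ be a ground state at mesh $h$ and let $f\colon\R^3\to\R^N$ be measurable with $|f|\leq2$. If a ball $U$ contains the $h$-neighborhood of $\{f\neq\sigma\}$, then
$$
\int_Ue(\sigma)\leq\sum_i\int_U\big(1+C\mu(f)+C\mu(f(\cdot+he_i))\big)J_i|D_if|^2 .
$$
\end{lemma}
\begin{proof}
For $a\in\R^N$ with $|a|<1/4$, define $P_a\colon\R^N\setminus\{a\}\to\Sp^{N-1}$ as follows. A point with $|p|<1/2$ is first moved along the ray from $a$ through $p$ to the sphere of radius $1/2$; all points are then normalized. For $|p|,|q|\leq2$ we have $|P_a(p)-P_a(q)|\leq C|p-q|/|p-a|$. If in addition $|p|,|q|\geq1/2$, then $P_a$ is the radial projection at both points, and
\begin{equation}\label{radial}
\left|\frac p{|p|}-\frac q{|q|}\right|^2\leq\frac{|p-q|^2}{|p||q|}.
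\end{equation}
Since $N\geq3$, the average of $|p-a|^{-2}$ over $a$ is bounded. In all cases, therefore, the average of $|P_a(p)-P_a(q)|^2$ is at most $(1+C\mu(p)+C\mu(q))|p-q|^2$. Compare $\sigma$ with $P_a\circ f$ and average over $a$.
\end{proof}

Define the scale-invariant energy
$$
\Theta(x,r):=r^{-1}\int_{B_r(x)}|D\sigma|^2 .
$$

\begin{lemma}\label{cacc.lem}
For a ground state $\sigma$ at mesh $h$, any $r\geq h$ and any $c\in\R^N$ with $|c|\leq1$,
$$
\Theta(x,r)\leq Cr^{-3}\int_{B_{3r}(x)}|\sigma-c|^2 .
$$
In particular, $\Theta(x,r)\leq C$.
\end{lemma}
\begin{proof}
Take $x=0$, and put $E(s)=\int_{B_s}e(\sigma)$ and $I=\int_{B_{3r}}|\sigma-c|^2$. We claim that
$$
E(s)\leq C(E(t)-E(s))+C(t-s)^{-2}I\qquad\text{for }r\leq s<t\leq2r.
$$
If $t-s\leq8h$, this follows from $E(s)\leq Ch^{-2}I$. Otherwise, apply Lemma \ref{proj.lem} on $B_t$ to $f=\chi c+(1-\chi)\sigma$, where $0\leq\chi\leq1$, $\chi=1$ on $B_{s+h}$, $\chi=0$ outside $B_{t-h}$ and $|\nabla\chi|\leq C/(t-s)$. Adding $CE(s)$ to both sides gives $E(s)\leq\frac{C}{C+1}E(t)+(t-s)^{-2}I$. The usual iteration \cite[Lemma V.3.1]{Gia} yields $E(r)\leq Cr^{-2}I$.
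\end{proof}

\subsection{Correctors and convergence of fluxes}

\begin{definition}\label{reg.def}
An environment $J$ is \emph{regular}, with homogenized constant $\bar J>0$, if there are functions $\phi_k$ and $S_{kij}=-S_{kji}$ on $\Z^3$ such that (with $h=1$)
\begin{equation}\label{corr.eq}
J_i(\delta_{ik}+D_i\phi_k)=\bar J\delta_{ik}+\sum_jD_j^-S_{kij}\qquad\text{for all }i,k,
\end{equation}
and $|\phi(x)|+|S(x)|\leq C_J(1+|x|)^{1/8}$ for some $C_J<\infty$.
\end{definition}

\begin{theorem}[\cite{GO,GNO,BMN}]\label{corr.thm}
For independent, identically distributed couplings in $[1,\Lambda]$ on $\Z^3$, equation \eqref{corr.eq} has stationary solutions $\phi$, $S$ with finite moments of all orders, where $\bar J$ is the deterministic effective conductance.
\end{theorem}

The bounds for $\phi$ are in \cite{GO,GNO} and those for $S$ in \cite{BMN}; see also \cite[Section 1.2]{AN}. By the Borel--Cantelli lemma, $J$ is almost surely regular. We also need the classical harmonic mean bound
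\begin{equation}\label{harm.mean}
\bar J\geq\left(\mathbb E[J_b^{-1}]\right)^{-1}.
\end{equation}

From now on all environments are regular. At mesh $h$ we rescale the correctors as $h\phi(\lfloor x_0+Ry\rfloor)$ and $hS(\lfloor x_0+Ry\rfloor)$, which preserves \eqref{corr.eq}, and we set
\begin{equation}\label{delta.def}
\delta:=h+\sup_{B_8}(|\phi|+|S|)\leq C(J)\,(|x_0|+R)^{1/8}R^{-1}.
\end{equation}
We only consider $\delta\leq1/4$. For a compactly supported function $g$ and any $w$, summation by parts and the antisymmetry of $S$ give
\begin{equation}\label{skew}
\sum_i\int g\,\big(J_i(\delta_{ik}+D_i\phi_k)-\bar J\delta_{ik}\big)D_iw=-\sum_{i,j}\int S_{kij}\,D_jg\;D_iw(\cdot+he_j).
\end{equation}

\begin{lemma}\label{flux.lem}
Consider a sequence of rescalings with $h\to0$, whose correctors tend to zero locally uniformly in an open set $\Omega$. Suppose that $w_n\to w$ in $L^2_\loc(\Omega)$, that $Dw_n$ is bounded in $L^2_\loc(\Omega)$, and that $Lw_n$ is bounded in $L^1_\loc(\Omega)$. Then $J_kD_kw_n\rightharpoonup\bar J\partial_kw$ in $L^2_\loc(\Omega)$.
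\end{lemma}
\begin{proof}
Apply \eqref{skew} to $w_n$ with $g\in C_c^\infty(\Omega)$. The right side tends to zero, and so does
$$
\sum_i\int gJ_iD_i\phi_kD_iw_n=-\sum_i\int\phi_kD_i^-(gJ_iD_iw_n).
$$
What remains is $\int g(J_k-\bar J)D_kw_n$.
\end{proof}

\subsection{Convergence to minimizing harmonic maps}
Fix a radial, radially nonincreasing function $\psi\in C_c^\infty(B_3)$ with $\psi=1$ on $B_2$. We keep track of the errors in the next lemma, since it is used quantitatively in Section \ref{sec:asym}.

\begin{lemma}\label{two.lem}
Let $\sigma$ be a ground state at mesh $h$. Let $v\colon\R^3\to\R^N$ be smooth, with $|v|\leq1$ and $|\nabla v|+|\nabla^2v|\leq K$, where $K\geq1$. Then
\begin{equation}\label{lower}
\int\psi\,e(\sigma)\geq\bar J\int\psi\left(2Dv\cdot D\sigma-|Dv|^2\right)-C\delta K^2,
\end{equation}
and for every $\theta\in(0,1/2)$,
\begin{equation}\label{upper}
\begin{split}
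\int\psi\,e(\sigma)\leq\bar J\int\psi|\nabla v|^2&+C\int_{B_4}(\theta+1-|v|^2)|\nabla v|^2+C\theta\\
&+\frac C\theta\left(\int_{B_3\setminus B_1}|\sigma-v|^2+\delta K^3\right).
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Let $f=v+\sum_k\phi_kD_kv$, so that
$$
D_if=\sum_k(\delta_{ik}+D_i\phi_k)D_kv+\sum_k\phi_k(\cdot+he_i)D_iD_kv .
$$
By \eqref{corr.eq}, $L(y_k+\phi_k)=0$. The linear Caccioppoli inequality thus gives $\|D\phi\|_{L^2(B_7)}\leq C$, and hence $\|Df\|_{L^2(B_7)}\leq CK$. Let $\zeta$ be supported in $B_6$, with $C^1$ norm $\|\zeta\|$. Taking $g=\zeta D_kv$ in \eqref{skew} and summing over $k$, we obtain
\begin{equation}\label{two.a}
\Big|\sum_i\int\zeta\,(J_iD_if-\bar JD_iv)\cdot D_iw\Big|\leq C\delta K\|\zeta\|\,\|Dw\|_{L^2(B_7)}.
\end{equation}
Take $w=f$. Summation by parts gives $|\int\zeta Dv\cdot D(f-v)|\leq C\delta K^2\|\zeta\|$, so
\begin{equation}\label{two.b}
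\Big|\int\zeta\left(e(f)-\bar J|Dv|^2\right)\Big|\leq C\delta K^2\|\zeta\| .
\end{equation}
Here $Dv$ may be replaced by $\nabla v$, since $|Dv-\nabla v|\leq ChK$. Inequality \eqref{lower} follows from $e(\sigma)\geq2\sum_iJ_iD_if\cdot D_i\sigma-e(f)$, together with \eqref{two.a}, \eqref{two.b} and Lemma \ref{cacc.lem}.

The left side of \eqref{upper} is bounded, so in proving it we may assume that $\theta>8h$ and that $\delta K$ is small; in particular $|f|\leq2$ on $B_8$. For $s\in[2,3]$, choose a cutoff $\chi$ with $\chi=1$ on $B_{s-\theta+h}$, $\chi=0$ outside $B_{s-h}$ and $|\nabla\chi|\leq C/\theta$. On $B_3$, both $\mu(f)$ and $\mu(f(\cdot+he_i))$ are at most $1-|v|^2+C\delta K$. Lemma \ref{proj.lem}, applied to $\chi f+(1-\chi)\sigma$, gives
\begin{equation*}
\begin{split}
\int_{B_s}e(\sigma)\leq\int_{B_s}e(f)&+C\int_{B_3}(1-|v|^2+\delta K)e(f)\\
&+C\int_{B_s\setminus B_{s-\theta}}\left(e(f)+e(\sigma)+\theta^{-2}|f-\sigma|^2\right).
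\end{split}
\end{equation*}
Now $\psi=\int1_{B_s}\,d\pi(s)$ for a probability measure $\pi$ on $[2,3]$ with bounded density. After integration in $s$, the last term is at most
$$
C\theta\int_{B_3}(e(f)+e(\sigma))+\frac C\theta\int_{B_3\setminus B_1}|f-\sigma|^2 .
$$
To conclude, use $|f-v|\leq C\delta K$ and apply \eqref{two.b} twice: with $\zeta=\psi$, and with $\zeta=\zeta_0(\theta+\delta K+1-|v|^2)$, where $\zeta_0$ is a cutoff for $B_3$ in $B_4$.
\end{proof}

Write $\sigma_R$ for the rescaling of $\sigma$ with center $0$ and scale $R$. The corresponding correctors tend to zero locally uniformly as $R\to\infty$.

\begin{proposition}\label{cpt.prop}
Let $\sigma$ be a ground state. Every sequence $R\to\infty$ has a subsequence along which $\sigma_R\to u$ in $L^2_\loc$, where $u\in W^{1,2}_\loc(\R^3,\Sp^{N-1})$ minimizes the Dirichlet energy on every ball. Moreover, $\int_{B_r}|\nabla u|^2\leq Cr$ for all $r$, and
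\begin{equation}\label{en.conv}
\int\psi\,e(\sigma_R)\to\bar J\int\psi|\nabla u|^2 .
\end{equation}
\end{proposition}
\begin{proof}
Lemma \ref{cacc.lem} provides the limit $u$ and the energy bound. Apply \eqref{lower} to a mollification of $u$, let $R\to\infty$, and then remove the mollification. This gives $\liminf\int\psi e(\sigma_R)\geq\bar J\int\psi|\nabla u|^2$.

Let $\tilde u\in W^{1,2}_\loc(\R^3,\Sp^{N-1})$ agree with $u$ outside $B_1$, and apply \eqref{upper} to a mollification $v$ of $\tilde u$. Let $R\to\infty$, then $v\to\tilde u$, and finally $\theta\to0$. In the second limit, $|\nabla v|^2$ converges in $L^1$ while $1-|v|^2\to0$ boundedly almost everywhere. We obtain $\limsup\int\psi e(\sigma_R)\leq\bar J\int\psi|\nabla\tilde u|^2$. This proves \eqref{en.conv} and minimality in $B_1$. Replacing $R$ by a fixed multiple gives minimality in any ball.
\end{proof}

\subsection{Small energy regularity}

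\begin{lemma}\label{eps.lem}
There exist $\eps_0>0$ and $\rho_0=\rho_0(J)$ with the following property. If $\sigma$ is a ground state at mesh $1$ and $\Theta(x,R)\leq\eps_0$, then
$$
\Theta(x,\rho)\leq C\rho/R\qquad\text{whenever }\max\{\rho_0,|x|^{1/4}\}\leq\rho\leq R .
$$
\end{lemma}
\begin{proof}
We claim that there are $\kappa,\eps_0,\delta_0\in(0,1)$ such that a rescaled ground state with $\delta\leq\delta_0$ and $\Theta(0,8)\leq\eps_0$ satisfies $\Theta(0,8\kappa)\leq\kappa\,\Theta(0,8)$. Fix $\kappa<1/24$, and suppose this fails for a sequence $\sigma_n$ with $\delta_n\to0$ and $\eps_n^2:=\Theta(0,8)\to0$. Let $w_n=(\sigma_n-c_n)/\eps_n$, where $c_n$ is the mean of $\sigma_n$ on $B_2$. A subsequence converges in $L^2_\loc(B_2)$ to some $w$ with $\int_{B_2}|\nabla w|^2\leq8$. By \eqref{el}, $\|Lw_n\|_{L^1(B_2)}\leq C\eps_n$, so $w$ is harmonic by Lemma \ref{flux.lem}. Lemma \ref{cacc.lem}, with $c$ the mean of $\sigma_n$ on $B_{24\kappa}$, now gives
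$$
\limsup_{n\to\infty}\eps_n^{-2}\Theta(0,8\kappa)\leq C\kappa^2\sup_{B_1}|\nabla w|^2\leq C\kappa^2 .
$$
For small $\kappa$ this is a contradiction, which proves the claim.

If $\rho\geq\max\{8,|x|^{1/4}\}$, then the rescaling with center $x$ and scale $\rho/8$ has $\delta\leq C(J)\rho^{-1/2}$, by \eqref{delta.def}. The claim therefore applies at every radius in the stated range once $\rho_0$ is large, and the lemma follows by iteration.
\end{proof}

\section{Asymptotics of nonconstant ground states}\label{sec:asym}

In this section $\sigma$ is a nonconstant ground state in a regular environment. Constants may depend on $J$ and $\sigma$, but they are unchanged when $\sigma$ is composed with an orthogonal map.

\subsection{The limit at infinity}
We recall the required facts about minimizing maps from domains in $\R^3$ to $\Sp^{N-1}$. The ratio $r^{-1}\int_{B_r}|\nabla u|^2$ is nondecreasing, and it is constant only when $u$ is $0$-homogeneous. Tangent maps at singular points are nonconstant $0$-homogeneous minimizers, obtained as strong $W^{1,2}_\loc$ limits. The same holds for tangent maps at infinity of a nonconstant entire minimizer for which the ratio is bounded \cite{SU82,Sim96}. For $N\geq4$ there are no singular points \cite{SU84}. For $N=3$, the nonconstant $0$-homogeneous minimizers are the maps $Qy/|y|$ with $Q\in O(3)$, whose ratio equals $8\pi$ \cite{BCL}.

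\begin{proposition}\label{blow.prop}
We have $N=3$, and every limit $u$ in Proposition \ref{cpt.prop} has the form $Qy/|y|$ with $Q\in O(3)$.
\end{proposition}
\begin{proof}
Suppose that $u=\lim\sigma_{R_n}$ is smooth near $0$. By Lemma \ref{cacc.lem}, there is $t>0$ such that $\Theta(0,tR_n)\leq\eps_0$ at mesh $1$ for all large $n$. Lemma \ref{eps.lem} gives $\Theta(0,\rho)\leq C\rho/(tR_n)\to0$ for each $\rho\geq\rho_0$, so $\sigma$ is constant, contrary to assumption.

Thus $u$ is singular at $0$, and $N=3$. As in \cite{AL}, the monotone ratio tends to $8\pi$ both at $0$ and at $\infty$, so $u$ is homogeneous.
\end{proof}

Let $V_R$ denote the potential \eqref{el} of $\sigma_R$.

\begin{lemma}\label{form.lem}
The convergence in Proposition \ref{blow.prop} is locally uniform in $\R^3\setminus\{0\}$. Moreover, for every compact set $\Gamma\subset\R^3\setminus\{0\}$ and every $\epsilon>0$, there is $C_{\Gamma,\epsilon}$ such that for large $R$,
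\begin{equation}\label{form}
\int V_R|g|^2\leq\epsilon\int|Dg|^2+C_{\Gamma,\epsilon}\int|g|^2\qquad\text{for all }g\in L^2\text{ supported in }\Gamma.
\end{equation}
\end{lemma}
\begin{proof}
We first show that, at mesh $1$,
\begin{equation}\label{morrey}
\Theta(x,\rho)\leq C(\rho/|x|)^{1/2}\qquad\text{for }1\leq\rho\leq|x| .
\end{equation}
Write $r=|x|$. By Proposition \ref{blow.prop} and Lemma \ref{cacc.lem}, there is $t>0$ such that $\Theta(x,tr)\leq\eps_0$ whenever $r$ is large. Lemma \ref{eps.lem} gives $\Theta(x,\rho)\leq C\rho/r$ for $r^{1/4}\leq\rho\leq tr$. For $1\leq\rho\leq r^{1/4}$ it follows that
$$
\Theta(x,\rho)\leq\int_{B_{r^{1/4}}(x)}|D\sigma|^2\leq Cr^{-1/2}.
$$
The remaining cases of \eqref{morrey} follow from $\Theta\leq C$. By Morrey's Dirichlet growth theorem, the multilinear interpolations of the $\sigma_R$ are bounded in $C^{1/4}_\loc(\R^3\setminus\{0\})$. This gives the first assertion.

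It suffices to prove \eqref{form} on each coset of the lattice, which we scale back to $\Z^3$. Let $B$ be a ball of radius $sR$ centered in $R\Gamma$, with $s$ small and $V1_B\not\equiv0$. Let $G(x)\leq C/(1+|x|)$ be the Green function of the lattice Laplacian $\Delta$, and set $U=G*(V1_B)>0$. Summing \eqref{morrey} over dyadic radii gives $U\leq Cs^{1/2}$ on $B$. For $g$ supported in $B$, the ground state substitution yields
$$
\sum\frac{V}{U}|g|^2=\sum\frac{-\Delta U}{U}|g|^2\leq\sum|Dg|^2,
$$
so that $\sum V|g|^2\leq Cs^{1/2}\sum|Dg|^2$. Inequality \eqref{form} follows by choosing $s$ small and using a partition of unity $\sum\chi_\alpha^2=1$ subordinate to such balls.
\end{proof}

\subsection{A balancing condition}
Fix a radial function $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. For a unit vector $a\in\R^3$, define the symmetric bilinear form
$$
F_a(u,v)=\int(\nabla u\cdot\nabla v)\,\partial_a\chi-\sum_j(\partial_au\cdot\partial_jv+\partial_av\cdot\partial_ju)\,\partial_j\chi .
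$$
It depends only on the restrictions of $u$ and $v$ to $B_1\setminus B_{1/2}$. If $\Phi_t(y)=y+t\chi(y)a$, then a change of variables gives
\begin{equation}\label{inner}
\int_{B_1}|\nabla(u\circ\Phi_t)|^2=\big(1+O(t^2)\big)\int_{B_1}|\nabla u|^2-tF_a(u,u).
\end{equation}
Let $\eta$ be a standard radial mollifier at scale $\ell:=R^{-1/10}$, and set $u_R=\eta*\eta*\sigma_R$.

\begin{lemma}\label{force.lem}
For large $R$ we have $|F_a(u_R,u_R)|\leq CR^{-1/80}$. If $\sigma_R\to u$ along a sequence, then $\nabla u_R\to\nabla u$ strongly in $L^2(B_2)$ along that sequence.
\end{lemma}
\begin{proof}
Lemma \ref{two.lem} applies to $u_R\circ\Phi_t$, for $|t|$ small, with $K=C\ell^{-2}$. Since $\delta\leq CR^{-7/8}$, we have $\delta K^3\leq C\ell^2$ and $|Du_R-\nabla u_R|\leq C\ell^2$. Lemma \ref{cacc.lem} and the Poincar\'e inequality give
$$
\int_{B_4}|\sigma_R-u_R|^2\leq C\ell^2,\qquad\int_{B_r}|\nabla u_R|^2\leq Cr\quad(\ell\leq r\leq4).
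$$
The quantity $1-|u_R(y)|^2$ is the variance of $\sigma_R$ under the density $(\eta*\eta)(y-\cdot)$. By the Poincar\'e inequality and \eqref{morrey}, it is at most $C\ell^{1/4}$ for $|y|\geq\ell^{1/2}$. Hence
$$
\int_{B_4}(1-|u_R|^2)|\nabla u_R|^2\leq C\ell^{1/4},
$$
and the same bound holds for $u_R\circ\Phi_t$. Taking $\theta=\ell$ in \eqref{upper}, we get
\begin{equation}\label{f.up}
\int\psi\,e(\sigma_R)\leq\bar J\int\psi|\nabla(u_R\circ\Phi_t)|^2+C\ell^{1/4}.
\end{equation}

Next put $g=\eta*D\sigma_R$, so that $Du_R=\eta*g$. Since $\psi$ is Lipschitz,
$$
\int\psi\,Du_R\cdot D\sigma_R=\int g\cdot\eta*(\psi D\sigma_R)\geq\int\psi|g|^2-C\ell\geq\int\psi|Du_R|^2-C\ell,
$$
where the last step is Jensen's inequality. Thus \eqref{lower} gives
\begin{equation}\label{f.low}
\int\psi\,e(\sigma_R)\geq\bar J\int\psi|\nabla u_R|^2-C\ell .
\end{equation}
Combining \eqref{inner}, \eqref{f.up} and \eqref{f.low}, we find $tF_a(u_R,u_R)\leq Ct^2+C\ell^{1/4}$. The choice $t=\pm\ell^{1/8}$ proves the first assertion. For the second, $\nabla u_R\rightharpoonup\nabla u$, while \eqref{f.low} and \eqref{en.conv} give $\limsup\int\psi|\nabla u_R|^2\leq\int\psi|\nabla u|^2$.
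\end{proof}

\subsection{Decay of the difference of two ground states}
Let $J,J',\sigma,\sigma'$ be as in Theorem \ref{comp.thm}. On a compact subset of $\R^3\setminus\{0\}$, the rescaled environments agree once $R$ is large. Set $\bar V=(V_R+V_R')/2$.

\begin{lemma}\label{diff.lem}
Let $\Omega'\Subset\Omega\Subset\R^3\setminus\{0\}$. For large $R$ and any $Q\in O(3)$, the difference $z=\sigma_R-Q\sigma_R'$ satisfies
$$
\int_{\Omega'}\left(|Dz|^2+\bar V|z|^2\right)+\|Lz\|_{L^1(\Omega')}^2\leq C\int_\Omega|z|^2 .
$$
\end{lemma}
\begin{proof}
By \eqref{el},
\begin{equation}\label{diff.eq}
-Lz=\bar Vz+\tfrac12(V_R-V_R')(\sigma_R+Q\sigma_R'),
\end{equation}
and the last term is orthogonal to $z$. Testing against $\zeta^2z$, with $\zeta\in C_c^\infty(\Omega)$, gives
$$
\int e(\zeta z)=\int\bar V\zeta^2|z|^2+\sum_i\int J_i(D_i\zeta)^2\,z\cdot z(\cdot+he_i).
$$
Together with \eqref{form}, this bounds $\int e(\zeta z)$ and $\int\bar V\zeta^2|z|^2$ by $C\int_\Omega|z|^2$. The bound on $Lz$ then follows from \eqref{diff.eq} and the Cauchy--Schwarz inequality, since $\bar V$ is locally bounded in $L^1$ and $|D_i\sigma_R|^2-|D_i\sigma_R'|^2=D_iz\cdot D_i(\sigma_R+Q\sigma_R')$.
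\end{proof}

Let $A=B_4\setminus \overline{B_{1/4}}$, and define
$$
\mD(R)=\min_{Q\in O(3)}\|\sigma_R-Q\sigma_R'\|_{L^2(A)}.
$$
Proposition \ref{blow.prop} shows that $\mD(R)\to0$. The following rate is the main estimate of the paper.

\begin{proposition}\label{decay.prop}
We have $\mD(R)\leq R^{-3/4}$ for all sufficiently large $R=2^j$.
\end{proposition}
\begin{proof}
Let $\beta=\limsup_{j\to\infty}j^{-1}\log_2\mD(2^j)\in[-\infty,0]$, and suppose for a contradiction that $\beta\geq-3/4$. Fix $\gamma\in(0,1/4)$, with $\gamma<|\beta|$ if $\beta\neq0$.

\smallskip
\emph{Choice of scales.} Put $s_j=\log_2\mD(2^j)-\beta j$, so that $\limsup s_j/j=0$. Take $i\to\infty$ along a sequence with $s_i/i\to0$, and let $j=j(i)$ maximize $s_j-\gamma|j-i|$ over $j\geq0$. Then $\gamma|j-i|\leq s_j-s_i\leq o(i+j)$, so $j/i\to1$ and $s_j/j\to0$. Moreover, $s_{j+k}\leq s_j+\gamma|k|$ for $k\geq-j$. Writing $R=2^j$ and $\eps=\mD(R)>0$, we have found a sequence $R\to\infty$ with
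\begin{equation}\label{peak}
\eps=R^{\beta+o(1)},\qquad\mD(2^kR)\leq2^{\beta k+\gamma|k|}\eps\quad(k\geq-j).
\end{equation}

\smallskip
\emph{Passage to the limit.} For each $R$, compose $\sigma'$ with an orthogonal map so that $Q=I$ attains $\mD(R)$. After passing to a subsequence and applying a common orthogonal map, both $\sigma_R$ and $\sigma'_R$ converge to $u(y)=y/|y|$, locally uniformly away from $0$.

Let $Q_k$ attain $\mD(2^kR)$, with $Q_0=I$. The annuli $2^kA$ and $2^{k+1}A$ overlap, and $\sigma_R'$ is close to $u$ on them. For fixed $k$ and large $R$, it follows that
$$
|Q_{k+1}-Q_k|\leq C\big(\mD(2^kR)+\mD(2^{k+1}R)\big).
$$
Hence $|Q_k-I|\leq C_k\eps$, and $w_R=(\sigma_R-\sigma_R')/\eps$ is bounded in $L^2_\loc(\R^3\setminus\{0\})$. By Lemma \ref{diff.lem}, we may assume that $w_R\to w$ in $L^2_\loc(\R^3\setminus\{0\})$, with $w\in W^{1,2}_\loc$, and that $(Q_k-I)/\eps\to X_k\in\mathfrak{so}(3)$ for every $k$. From \eqref{peak} we get
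\begin{equation}\label{growth}
\|(w-X_ku)(2^k\,\cdot)\|_{L^2(A)}\leq2^{\beta k+\gamma|k|}\qquad\text{for all }k\in\Z .
\end{equation}
Using $Q=\exp(\eps X)$ in the definition of $\mD(R)$, we also get
\begin{equation}\label{nontriv}
\|w-Xu\|_{L^2(A)}\geq1\qquad\text{for all }X\in\mathfrak{so}(3).
\end{equation}

Since $w_R\cdot(\sigma_R+\sigma_R')=0$, we have $w\cdot u=0$. Equation \eqref{el} implies the usual conservation law $\sum_iD_i^-(\sigma_R\times J_iD_i\sigma_R)=0$. Subtracting the same law for $\sigma_R'$ gives
$$
\sum_iD_i^-\big(w_R\times J_iD_i\sigma_R+\sigma_R'\times J_iD_iw_R\big)=0 .
$$
Lemma \ref{flux.lem} applies to $\sigma_R$ by \eqref{el}, and to $w_R$ by Lemma \ref{diff.lem}. In each product one factor converges strongly and the other weakly. Therefore $\operatorname{div}(w\times\nabla u+u\times\nabla w)=0$, which is the Jacobi equation
$$
u\times(\Delta w+|\nabla u|^2w)=0\qquad\text{in }\R^3\setminus\{0\}.
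$$

\smallskip
\emph{Separation of variables.} In polar coordinates $y=r\omega$, we may regard $w(r\,\cdot)$ as a tangent vector field on $\Sp^2$. The equation becomes
$$
w_{rr}+\frac2rw_r-\frac1{r^2}(\Delta_H-2)w=0,
$$
where $\Delta_H$ is the Hodge Laplacian. Its eigenvalues are $l(l+1)$ for $l\geq1$. The coefficient of each eigenfield in $w$ is thus a combination of two powers $r^\alpha$ with $\alpha(\alpha+1)=l(l+1)-2$. For $l\geq2$, both exponents satisfy $|\alpha|>1$. For $l=1$ they are $0$ and $-1$, and the eigenspace is spanned by the Killing fields $X\omega$ and the fields $p^\top=p-(p\cdot\omega)\omega$, $p\in\R^3$.

Project \eqref{growth} onto each eigenfield and let $k\to\pm\infty$. Apart from a term $Xu$, every power occurring in $w$ must have its exponent in $[\beta-\gamma,\beta+\gamma]$. This interval lies in $(-1,1)$, and contains $0$ only if $\beta=0$. In view of \eqref{nontriv}, we conclude that
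$$
\beta=0\qquad\text{and}\qquad w=Xu+p^\top\quad\text{with }p\neq0 .
$$

\smallskip
\emph{The conformal mode.} Now $\eps=R^{o(1)}$, so Lemma \ref{force.lem} gives
$$
F_a\Big(u_R+u_R',\frac{u_R-u_R'}\eps\Big)=\frac{F_a(u_R,u_R)-F_a(u_R',u_R')}{\eps}\to0 .
$$
The gradient of the first argument converges strongly to $2\nabla u$. The second argument is $\eta*\eta*w_R$. Its gradient differs from $\eta*\eta*Dw_R$ by $O(\ell^2/\eps)=o(1)$, and so converges weakly to $\nabla w$ on $B_1\setminus B_{1/2}$. Hence $F_a(u,w)=0$ for every $a$.

On the other hand, $u$ and $w$ are $0$-homogeneous and $\chi$ is radial, so only the first term of $F_a(u,w)$ contributes. Since $\nabla u\cdot\nabla w=r^{-2}\operatorname{div}_{\Sp^2}w=-2r^{-2}\,p\cdot\omega$,
$$
F_a(u,w)=-2\int_0^1\chi'(r)\,dr\int_{\Sp^2}(p\cdot\omega)(a\cdot\omega)\,d\omega=\frac{8\pi}3\,p\cdot a .
$$
Thus $p=0$, a contradiction.
\end{proof}

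\section{Nonexistence of nonconstant ground states}

\subsection{Proof of Theorem \ref{comp.thm}}
Let $R=2^j$ be large, and compose $\sigma'$ with the orthogonal map attaining $\mD(R)$. This does not change $|\nabla_b\sigma'|$. Set
$$
m=\tfrac12(\sigma_R+\sigma_R'),\qquad z=\sigma_R-\sigma_R',\qquad A'=B_3\setminus B_{1/2}.
$$
By Lemma \ref{form.lem}, $|z|\leq1$ on $A'$. By Lemma \ref{diff.lem} and Proposition \ref{decay.prop},
\begin{equation}\label{small}
\int_{A'}\left(|z|^2+|Dz|^2+\bar V|z|^2\right)\leq CR^{-3/2}.
\end{equation}

Choose a smooth function $\lambda\colon\R^3\to[-\frac12,\frac12]$ with $\lambda=-\frac12$ on $B_1$ and $\lambda=\frac12$ outside $B_2$. Since $m\cdot z=0$, both vectors $m\pm\lambda z$ have squared length $1-(\frac14-\lambda^2)|z|^2\geq\frac34$. Let
$$
\tau_\pm=\frac{m\pm\lambda z}{|m\pm\lambda z|}.
$$
Then $(\tau_+,\tau_-)$ equals $(\sigma_R,\sigma_R')$ outside $B_2$, and equals $(\sigma_R',\sigma_R)$ in $B_1$. On the $h$-neighborhood of $B_2\setminus B_1$, inequality \eqref{radial} and the parallelogram law give
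$$
|D_i\tau_+|^2+|D_i\tau_-|^2\leq\big(1+C|z|^2+C|z(\cdot+he_i)|^2\big)\big(2|D_im|^2+2|D_i(\lambda z)|^2\big).
$$
Also $2|D_im|^2\leq|D_i\sigma_R|^2+|D_i\sigma_R'|^2$. On this region, where $J=J'$, the total energy of $\tau_+$ and $\tau_-$ therefore exceeds that of $\sigma_R$ and $\sigma'_R$ by at most $CR^{-3/2}$, by \eqref{small}.

Compare $\sigma_R$ with $\tau_+$ for the couplings $J$, compare $\sigma_R'$ with $\tau_-$ for $J'$, and add the two inequalities. Since lattice energies are $R$ times the rescaled ones, we obtain
$$
0\leq\sum_b(J_b-J_b')\left(|\nabla_b\sigma'|^2-|\nabla_b\sigma|^2\right)+CR^{-1/2}.
$$
Letting $R\to\infty$ completes the proof.\qed

\subsection{Proof of Theorem \ref{main.thm}}
By Theorem \ref{corr.thm} and Proposition \ref{blow.prop}, we may assume $N=3$. Let $\mG(J)$ be the set of nonconstant ground states, and put
$$
I_b(J)=\inf_{\sigma\in\mG(J)}|\nabla_b\sigma|^2 .
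$$
The pairs $(J,\sigma)$ for which $\sigma$ is a ground state form a compact metrizable space in the product topology. The events $\{\mG\neq\varnothing\}$ and $\{I_b<c\}$ are projections of open subsets of this space. They are thus countable unions of compact sets, and in particular measurable. By ergodicity, the first has probability zero or one. Suppose that it has probability one.

By Lemma \ref{cacc.lem}, $\sum_{b\subset B_R}I_b\leq CR$ almost surely, with a deterministic constant. The number of bonds of each direction in $B_R$ is of order $R^3$, and $\mathbb E[I_b]$ is translation invariant. Hence $I_b=0$ almost surely.

Fix $b$, and obtain $J'$ from $J$ by resampling $J_b$ independently. Since $J'$ has the same law as $J$, almost surely both environments are regular, $\mG(J')\neq\varnothing$, and $I_b(J')=0$. On the event $J_b'<J_b$, Theorem \ref{comp.thm} gives
$$
|\nabla_b\sigma|^2\leq I_b(J')=0\qquad\text{for all }\sigma\in\mG(J).
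$$
Let $J_*=\min\supp\nu$. Conditionally on $J$, the event $J'_b<J_b$ has positive probability whenever $J_b>J_*$. By Fubini's theorem, almost surely
\begin{equation}\label{weakest}
(J_b-J_*)|\nabla_b\sigma|=0\qquad\text{for all bonds }b\text{ and all }\sigma\in\mG(J).
\end{equation}

Take such a regular $J$, a state $\sigma\in\mG(J)$, and a sequence with $\sigma_R\to u=Qy/|y|$. By \eqref{weakest}, $J_kD_k\sigma_R=J_*D_k\sigma_R\rightharpoonup J_*\partial_ku$. By Lemma \ref{flux.lem}, the same sequence converges weakly to $\bar J\partial_ku$. Thus $\bar J=J_*$. But $\nu$ is not a point mass, so \eqref{harm.mean} gives $\bar J>J_*$. This contradiction proves the theorem.\qed

\begin{proof}[Proof of Corollary \ref{main.cor}]
A pointwise limit of minimizers in boxes increasing to $\Z^3$ is a ground state, which gives (i). For (ii), fix a box and $\epsilon>0$. The energy in the box is a uniformly Lipschitz function of the spins. For any boundary condition, the probability that it exceeds its minimum by more than $\epsilon$ is therefore at most $Ce^{-\epsilon/(2T)}$, with $C$ independent of $T$ and of the boundary condition. Every weak limit of Gibbs measures as $T\to0$ is consequently supported on ground states, and these are constant.
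\end{proof}

\section{Appendix}

\subsection{Hedgehogs in the absence of disorder}
For completeness, we verify that the assumption on $\nu$ in Theorem \ref{main.thm} cannot be dropped. The argument is the vector analog of the use of antiperiodic boundary conditions in the Ising model.

\begin{proposition}
If $J\equiv1$, there is a nonconstant ground state $\Z^3\to\Sp^2$.
\end{proposition}
\begin{proof}
Let $P_i\in O(3)$ reverse the $i$-th coordinate. Among configurations with $\sigma(x+ne_i)=P_i\sigma(x)$ for $i=1,2,3$, choose one, $\sigma_n$, of least energy per period. Its multilinear interpolation is a section of a rank three vector bundle over $\R^3/n\Z^3$. The section $(\cos(\pi x_i/n))_{i=1}^3$ of this bundle has exactly one zero, which is transverse. By intersection theory modulo $2$, every continuous section has a zero. Hence there is a unit cube whose eight spins contain $0$ in their convex hull.

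Translate this cube to the origin and pass to a pointwise subsequential limit as $n\to\infty$. The limit is nonconstant. Every modification supported in a box of side less than $n-2$ extends to a configuration with the same twisted periodicity, so $\sigma_n$ is minimizing in all such boxes. The limit is therefore a ground state.
\end{proof}

\end{document}
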